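\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\Hb}{\overline H}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Differentiability of non-convex effective Hamiltonians]
{Randomly forced non-convex viscous HJ equations: differentiability of the
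effective Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Stochastic homogenization, non-convex Hamilton-Jacobi equation,
effective Hamiltonian, random forcing, superconcentration.}
\subjclass[2020]{35B27, 35F21, 60H15, 60H07, 60K37.}

\begin{abstract}
We study viscous Hamilton-Jacobi (HJ) equations driven by a Gaussian forcing
which is white in time and smooth in space. The Hamiltonian is an arbitrary
Lipschitz function, and need not be convex or differentiable. We prove that, in
one space dimension and for a compactly supported unimodal spatial covariance,
the effective Hamiltonian is continuously differentiable. The modulus of
continuity of its derivative depends on the Hamiltonian only through its
Lipschitz constant. The proof plays two estimates against each other: solutions
with linear initial data become as rough as Brownian motion on large scales, yet
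they homogenize at a rate faster than $\sqrt\eps$. The second estimate holds in
every dimension. As an application, we show that small perturbations of a linear
datum, down to size $\sqrt\eps$, are transported rigidly at a deterministic
speed.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the family of viscous Hamilton-Jacobi equations
\begin{equation}\label{HJe}\tag{HJ$_\eps$}
\partial_t u^\eps-\eps\Delta u^\eps+H(D_xu^\eps)
=\xi\Big(\frac t\eps,\frac x\eps\Big)\quad\text{in }(0,+\infty)\times\R^d,
\end{equation}
where $\eps>0$ and the Hamiltonian $H$ is a Lipschitz function on $\R^d$. The
forcing $\xi$ is a centered Gaussian field, white in time, with a smooth and
compactly supported spatial covariance $R$. No convexity, coercivity or
smoothness is required of $H$. Such equations govern zero-sum stochastic
differential games with bounded controls and a random running cost. They are
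also standard models of a growing interface.

Let $u^\eps_\theta$ be the solution with initial datum $\langle\theta,x\rangle$.
We call $\Hb:\R^d\to\R$ the \emph{effective Hamiltonian} if
\begin{equation}\label{intro linear}
u^\eps_\theta(t,x)\to\langle\theta,x\rangle-t\Hb(\theta)
\quad\text{as $\eps\to0^+$, for every }\theta\in\R^d .
\end{equation}
The principle that linear data determine the homogenized equation goes back to
Lions, Papanicolaou and Varadhan \cite{LPV}. Davini and Kosygina \cite{DK}
extended it to viscous equations, and used it to homogenize a class of
non-convex equations in static random media on the line. General non-convex
Hamiltonians in that setting were treated in \cite{ATY,Gao} without viscosity
and in \cite{DKY} with viscosity. In higher dimensions ergodicity is not enough
\cite{Zil,FFZ,Jin}, and positive results are available under finite range of
dependence together with structural conditions \cite{AC,DSZ}. For convex
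Hamiltonians in time-dependent media we refer to \cite{KV,JST,See}.

Much less is known about $\Hb$ itself. The general theory gives continuity, and
viscosity alone does not give differentiability: the example
$|p|^2/2-b(x,\omega)|p|$ in \cite[Section 4.2]{DK} has an effective Hamiltonian
with a corner at the origin, although the diffusion is uniformly elliptic. Under
a forcing that decorrelates in time one expects $\Hb$ to be smooth. Indeed, the
Kardar-Parisi-Zhang (KPZ) description of the fluctuations \cite{KPZ,BK} rests on
a Taylor expansion of the growth velocity. However, even the first derivative is
hard to obtain. For convex $H$ its existence is equivalent to the strict
convexity of the effective Lagrangian. This is the counterpart of the strict
convexity of the limit shape in first-passage percolation, which has only
recently been established for exponential weights in the plane \cite{OAI}. The
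dual property, differentiability of the effective Lagrangian or shape function,
is proved for several models in \cite{BD,OAI,JRS}. These works all rely on a
representation of the solution by optimization over paths. To our knowledge, in
the absence of convexity, differentiability in a time-dependent random medium
was known only for models with explicit invariant measures.

Our main result (Theorem \ref{main}) settles the question for \eqref{HJe} on the
line. If $d=1$ and $R$ is nonincreasing on $[0,+\infty)$, then \emph{for every
Lipschitz $H$ the effective Hamiltonian is of class $C^1$}, and
\begin{equation}\label{intro modulus}
|\Hb'(\theta_1)-\Hb'(\theta_2)|\le
C\exp\Big(-c\sqrt{\log(1/|\theta_1-\theta_2|)}\Big)
\quad\text{for }0<|\theta_1-\theta_2|\le1 .
\end{equation}
The constants depend only on the forcing and on the Lipschitz constant of $H$.
Without forcing one has $\Hb=H$, so an arbitrarily weak noise removes every
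corner. As a consequence, linearization commutes with homogenization: the
solution with datum $\theta x+\sqrt\eps\,g(x)$ equals
\[
\theta x-t\Hb(\theta)+\sqrt\eps\,g\big(x-t\Hb'(\theta)\big)+o(\sqrt\eps),
\]
see Corollary \ref{transport}. A rigid transport of this kind is known for the
fluctuations of the asymmetric exclusion process \cite{FF}.

The proof compares two estimates. The first (Proposition \ref{rough}) says that,
in microscopic variables and at large times, the increments of the solution over
a distance $L$ fluctuate on the scale $\sqrt L$. The second (Theorem \ref{rate})
says that the error in \eqref{intro linear} is at most
\begin{equation}\label{intro rate}
C\sqrt\eps\,\exp\big(-c\sqrt{|\log\eps|}\big),
\end{equation}
uniformly in $\theta$ and in every dimension. Thus the fluctuations of size
$\sqrt L$ are large enough to follow the effective equation over times of order
$L$. A corner of $\Hb$ would erode them faster than the forcing can restore
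them. We make this precise by applying the sup-convolution \cite{LL} to the
solution. The outcome is a pair of approximate mean value inequalities for $\Hb$
at every point and every small scale (Proposition \ref{meanvalue}), and
\eqref{intro modulus} follows from a maximum principle.

The size of the gain in \eqref{intro rate} matters. Martingale concentration
stops at $\sqrt\eps$; compare the rate $\sqrt{\eps|\log\eps|}$ obtained for
oriented games in \cite{DSZ}. The method of Benjamini, Kalai and Schramm
\cite{BKS03} bounds the variance at time $t$ by $Ct/\log t$, see \cite{MN,GK1}
for convex equations and \cite{Cha} for monotone growth models. A logarithmic
gain would let our argument exclude corners, which is all that is needed for a
convex function. It would not give differentiability without convexity, see
Remark \ref{why}. We prove the variance bound $Ct\,e^{-c\sqrt{\log t}}$
(Proposition \ref{variance}). Stronger bounds are known for rotationally
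invariant first-passage percolation \cite{BSS}, see also \cite{AB}, through
arguments based on geodesics, which we do not have here.

Several tools in the proof have a history. Derivatives with respect to the noise
are represented by a backward diffusion, as in \cite{Cha}. Gaussian integration
by parts was applied to the increments of the KPZ equation in \cite{GK2,GQ}. We
view the Wiener chaos expansion as the law of a random set, following
\cite{BKS99,GPS}, and we average over translations, an idea of \cite{BKS03}. The
passage from fluctuations to the deterministic error is in the spirit of
\cite{Ale}. What we add is the use of independent translations of many time
slabs, and the derivation of regularity of $\Hb$ from roughness of the solution.

The estimates \eqref{intro modulus} and \eqref{intro rate} are not expected to be
sharp: for $d=1$ the conjectured rate at a generic slope is $\eps^{2/3}$. We do
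not prove H\"older continuity of $\Hb'$, nor differentiability for $d\ge2$, and
superlinear Hamiltonians are not covered.\medskip

Section \ref{sec prelim} collects the assumptions and the basic facts on
solutions and on Gaussian calculus. In Section \ref{sec rate} we prove the rate
\eqref{intro rate} in any dimension. Section \ref{sec diff} contains the
differentiability theorem and its consequences.

\section{Preliminaries}\label{sec prelim}

Let $W$ be a white noise on $\R\times\R^d$, defined on a probability space
$(\Omega,\mathcal F,\PP)$. We write $\|\cdot\|_q$ for the norm of $L^q(\PP)$.
The following assumptions are in force throughout:
\begin{itemize}
\item[(H1)] $|H(p)-H(p')|\le\Lambda|p-p'|$ for all $p,p'\in\R^d$;\smallskip
\item[(F1)] $\xi(t,x)=\int\rho(x-y)W(t,y)\,dy$, where $\rho\in C_c^\infty(\R^d)$
and $\rho\not\equiv0$.
\end{itemize}
The spatial covariance $R(x):=\int\rho(x+y)\rho(y)\,dy$ is smooth and even. We
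fix $r_0>0$ such that $R(x)=0$ for $|x|\ge r_0$. In Section \ref{sec diff} we
shall also assume
\begin{itemize}
\item[(F2)] $d=1$ and $R$ is nonincreasing on $[0,+\infty)$.
\end{itemize}
This holds, for instance, if $\rho$ is even and nonincreasing on $[0,+\infty)$.

The letters $C,c$ stand for positive constants which depend only on $d$,
$\Lambda$ and $\rho$, and may change from line to line. Further dependence is
shown by a subscript. We set
\[
\psi(t):=\exp\big(-\sqrt{\log t}\big),\qquad t\ge1 .
\]
Since $\psi(2^kt)^2\le\psi(2^k)\psi(t)$, and
$\psi(2^k)\le\psi(2^n)/\psi(2^{n-k})$ for $k\le n$, we have for every $\gamma>0$
\begin{equation}\label{psi}
\sum_{k\ge0}\psi(2^kt)^\gamma\le C_\gamma\,\psi(t)^{\gamma/2},\qquad
\sum_{k=0}^n2^{k/2}\psi(2^k)^\gamma\le C_\gamma\,2^{n/2}\psi(2^n)^\gamma .
\end{equation}
For a random function $f$ on $\R^d$ and $\tau>0$ we put
\[
\cN_\tau(f):=\sup_{x\in\R^d}\Big\|\sup_{x+[0,\tau]^d}|f|\,\Big\|_2 .
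\]

We work with the unscaled equation
\begin{equation}\label{HJ1}\tag{HJ$_1$}
\partial_tu-\Delta u+H(D_xu)=\xi ,
\end{equation}
and recover the solutions of \eqref{HJe} as $u^\eps(t,x)=\eps u(t/\eps,x/\eps)$.
Let $G_t$ be the heat kernel and
$z(t,x):=\int_0^t\!\int(G_{t-s}*\rho)(x-y)\,W(ds,dy)$. Almost surely, $z$ and its
spatial derivatives are continuous and grow at most polynomially in $x$, locally
uniformly in $t$. Let $\cP$ be the space of continuous functions on $\R^d$ of at
most polynomial growth. The solution of \eqref{HJ1} which equals $f\in\cP$ at
time $s\ge0$ is defined pathwise by
\begin{equation}\label{mild}
u(t)=z(t)+G_{t-s}*\big(f-z(s)\big)-\int_s^tG_{t-r}*H(D_xu(r))\,dr .
\end{equation}
By (H1), existence and uniqueness follow from the contraction principle in the
norms $\sup\,(1+|x|)^{-k}\big(|u|+\sqrt{t-s}\,|D_xu|\big)$. We write
$u(t)=S_{s,t}f$. The maps $S_{s,t}$ form a flow and commute with the addition of
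constants. Moreover, $S_{s,t}$ depends only on the noise in $(s,t)\times\R^d$
and has the law of $S_{0,t-s}$.

By a \emph{drift} we mean a measurable field $b(t,x)$ with $|b|\le\Lambda$. The
associated \emph{backward diffusion} started at $(t,x)$ solves
\[
X_s=x-\int_s^tb(r,X_r)\,dr+\sqrt2\,B_{t-s},\qquad s\le t,
\]
where $B$ is a Brownian motion. It is unique in law and has the strong Markov
property \cite{SV}, stopping times being understood in the backward direction.
Its law and expectation, for a fixed realization of $W$, are denoted by
$\bP^{t,x}$ and $\bE^{t,x}$.

\begin{lemma}\label{linear}
Let $0\le s\le t$ and let $f,g\in\cP$, possibly depending on $W$. There is a
drift such that
\begin{equation}\label{repr}
S_{s,t}f(x)-S_{s,t}g(x)=\bE^{t,x}\big[(f-g)(X_s)\big]\quad\text{for all }x\in\R^d.
\end{equation}
In particular $S_{s,t}$ preserves order, and for $\tau\ge\max\{1,t-s\}$
\begin{equation}\label{local}
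\cN_\tau\big((S_{s,t}f-S_{s,t}g)_+\big)\le C\,\cN_\tau\big((f-g)_+\big).
\end{equation}
\end{lemma}

\begin{proof}
By (H1), the difference $w$ of the two solutions satisfies
$\partial_tw-\Delta w+\langle b,D_xw\rangle=0$ for some drift $b$. It lies locally
in every parabolic Sobolev space $W^{1,2}_q$, so the It\^o-Krylov formula gives
\eqref{repr}. Since $|X_s-x|\le\Lambda\tau+\sqrt2|B_{t-s}|$, the probability that
$X_s-x\in\tau(j+[0,1]^d)$ is at most $Ce^{-|j|}$, whatever the drift. Summing
over $j\in\Z^d$ we get \eqref{local}.
\end{proof}

Let $u_\theta$ be the solution with $u_\theta(0,x)=\langle\theta,x\rangle$, and set
\[
h_\theta(t,x):=u_\theta(t,x)-\langle\theta,x\rangle,\qquad
m_\theta(t):=\EE\,h_\theta(t,0).
\]
The field $h_\theta$ is stationary in $x$, and \eqref{repr} yields
\begin{equation}\label{lip theta}
|h_\theta(t,x)-h_{\theta'}(t,x)|\le\Lambda t\,|\theta-\theta'| .
\end{equation}
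Differentiating \eqref{mild} in $x$ and using stationarity and Gronwall's lemma,
we find that $\EE|D_xh_\theta(t,0)|\le C$ for $t\le1$. As
$m_\theta(t)=-\int_0^t\EE\,H(D_xu_\theta(s,0))\,ds$, it follows that
\begin{equation}\label{short}
|m_\theta(t)+tH(\theta)|\le C\quad\text{for }0\le t\le1 .
\end{equation}

\begin{remark}\label{smooth}
Mollification gives Hamiltonians $H_n$ with bounded second derivatives which
satisfy (H1) and converge uniformly to $H$. The corresponding solutions differ
from $u_\theta$ by at most $t\|H_n-H\|_\infty$, and our constants do not depend on
$n$. Hence Theorem \ref{rate} passes to the limit, with uniform convergence of the
effective Hamiltonians. So does Theorem \ref{main}, by the Arzel\`a-Ascoli
theorem. In the proofs of these two theorems, including the auxiliary statements,
we therefore assume that $H$ is smooth with bounded second derivatives.
\end{remark}

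For fixed $\theta$, we call \emph{characteristic} the backward diffusion with
drift $DH(D_xu_\theta)$. We denote by $\cD$ the Malliavin derivative and by
$\mathbb D^{1,q}$ the corresponding Sobolev spaces, see \cite{Nua}.

\begin{lemma}\label{malliavin}
We have $u_\theta(t,x)\in\mathbb D^{1,q}$ for every $q<\infty$ and, $X$ being the
characteristic,
\[
\cD_{s,y}u_\theta(t,x)=\mathbf 1_{(0,t)}(s)\,\bE^{t,x}\big[\rho(X_s-y)\big].
\]
\end{lemma}

\begin{proof}
Replacing $W$ by $W+f$, with $f\in L^2(\R\times\R^d)$, adds the source $\rho*f$ to
\eqref{HJ1}. Call the new solution $u^f$. As in Lemma \ref{linear},
\[
u^f(t,x)-u_\theta(t,x)=\bE^{t,x}\int_0^t(\rho*f)(s,X_s)\,ds
\]
for the drift $b^f=\int_0^1DH\big(\lambda D_xu^f+(1-\lambda)D_xu_\theta\big)d\lambda$.
The right-hand side is bounded by $\sqrt{tR(0)}\,\|f\|_{L^2}$. By Rademacher's
theorem on Wiener space \cite{ES}, a measurable functional which is Lipschitz
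along the Cameron-Martin space belongs to every $\mathbb D^{1,q}$, and its
Malliavin derivative is its G\^ateaux derivative. Finally, \eqref{mild} shows
that $b^{\lambda f}\to DH(D_xu_\theta)$ uniformly on $[0,t]\times\R^d$ as
$\lambda\to0$. The laws of the diffusions then converge in total variation by
Girsanov's theorem.
\end{proof}

For a time interval $I$ and $a\in\R^d$, let $T^I_a$ be the measure preserving map
which replaces $W(s,y)$ by $W(s,y+a)$ for $s\in I$ and leaves the rest of the noise
unchanged. Then $h_\theta(t,x)\circ T^I_a=h_\theta(t,x+a)$ if $I\supseteq(0,t)$.
For $F\in\mathbb D^{1,2}$,
\begin{equation}\label{shiftD}
\cD_{s,y}(F\circ T^I_a)=(\cD_{s,y-a}F)\circ T^I_a\quad\text{for }s\in I .
\end{equation}
The next identity is the usual formula for the generator of a second quantized
group.

\begin{lemma}\label{ibp}
Let $F,G\in\mathbb D^{1,2}$ and assume that $D_y\cD_{s,y}F$ is square integrable on
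$\Omega\times\R\times\R^d$. Then
\[
\EE\big[(F\circ T_a^I-F)\,G\big]=-\int_0^1\EE\int_I\int
\big\langle a,D_y\cD_{s,y}(F\circ T^I_{\lambda a})\big\rangle\,\cD_{s,y}G
\;dy\,ds\,d\lambda .
\]
\end{lemma}

\begin{proof}
By orthogonality it is enough to treat multiple Wiener integrals $F=J_n(f)$ and
$G=J_n(g)$ with symmetric kernels. Then $F\circ T^I_a=J_n(f^a)$, where $f^a$ is
obtained from $f$ by replacing $y_j$ by $y_j-a$ whenever $s_j\in I$. The
derivative of $n!\,(f^{\lambda a},g)_{L^2}$ in $\lambda$ is a sum of $n$ equal
terms, namely
$-n\,n!\,(\mathbf 1_I(s_1)\langle a,D_{y_1}f^{\lambda a}\rangle,g)_{L^2}$. This
gives the formula, because $\cD_{s,y}J_n(f)=nJ_{n-1}(f(s,y,\cdot))$.
\end{proof}

We end with the \emph{spectral measure} of a random variable
$F=\EE F+\sum_{n\ge1}J_n(f_n)$. Let $\hat f_n(s_1,k_1,\dots,s_n,k_n)$ be the unitary
Fourier transform of $f_n$ in the space variables. We let $\cQ$ be the measure on
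$\bigsqcup_{n\ge1}(\R\times\R^d)^n$ with density $n!\,|\hat f_n|^2$, and on this
space we define
\[
\Sigma:=\{s_1,\dots,s_n\},\qquad P_I:=\sum_{j:\ s_j\in I}k_j .
\]
The total mass of $\cQ$ is $\Var F$, and
\begin{equation}\label{count}
\int\#(\Sigma\cap I)\,d\cQ=\EE\int_I\int|\cD_{s,y}F|^2\,dy\,ds .
\end{equation}
Composition with $T^I_a$ multiplies $\hat f_n$ by $e^{-i\langle a,P_I\rangle}$.
Integrating out the noise in $I\times\R^d$ multiplies it by the indicator of
$\{\Sigma\cap I=\emptyset\}$.

\section{Homogenization: a rate for linear initial data}\label{sec rate}

In this section the dimension is arbitrary. Our goal is the following estimate.

\begin{theorem}\label{rate}
Assume (H1) and (F1). There exists a $\Lambda$-Lipschitz function
$\Hb:\R^d\to\R$, with $|\Hb-H|\le C$, such that
\[
\cN_t\big(h_\theta(t,\cdot)+t\Hb(\theta)\big)\le C\sqrt t\,\psi(t)^c
\quad\text{for all $\theta\in\R^d$ and $t\ge1$.}
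\]
\end{theorem}

\begin{remark}
Taking $t=1/\eps$, we see that the supremum of
$|u^\eps_\theta(1,x)-\langle\theta,x\rangle+\Hb(\theta)|$ over a unit cube is
bounded in $L^2(\PP)$ by \eqref{intro rate}.
\end{remark}

The theorem rests on two propositions. The first says that translating the noise
before a given time has at most a diffusive effect.

\begin{prop}\label{diffusive}
For all $\theta,a\in\R^d$, $t>0$, $s\in\R$ and $q<\infty$,
\begin{itemize}
\item[(i)] $\|h_\theta(t,a)-h_\theta(t,0)\|_q\le C_q\,|a|^{1/2}$;\smallskip
\item[(ii)] $\|u_\theta(t,0)\circ T_a^{(-\infty,s)}-u_\theta(t,0)\|_2\le C\,|a|^{1/2}$.
\end{itemize}
\end{prop}

By (i), stationarity, Kolmogorov's continuity theorem and scaling, for every $r>0$
\begin{equation}\label{holder}
\Big\|\sup_{|x|,|y|\le r,\ x\ne y}
\frac{|h_\theta(t,x)-h_\theta(t,y)|}{|x-y|^{1/4}}\Big\|_q\le C_q\,r^{1/4}.
\end{equation}

\begin{prop}\label{variance}
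For all $\theta\in\R^d$ and $t\ge1$ we have $\Var u_\theta(t,0)\le C\,t\,\psi(t)^c$.
\end{prop}

We first deduce the theorem from these facts.

\begin{proof}[Proof of Theorem \ref{rate}]
Divide $[0,t]^d$ into $N^d$ equal cubes. We use Proposition \ref{variance} at one
point of each cube and \eqref{holder} inside the cubes, and obtain
\[
\cN_t\big(h_\theta(t,\cdot)-m_\theta(t)\big)\le
C\sqrt t\,\big(N^{d/2}\psi(t)^c+N^{-1/4}\big).
\]
If $N$ is the integer part of a small power of $1/\psi(t)$, the right-hand side is
at most $C\sqrt t\,\psi(t)^c$, with a new $c$.

Let $0\le s\le t$. We apply \eqref{local} on the interval $[t,t+s]$ to the data
$u_\theta(t,\cdot)$ and $\langle\theta,\cdot\rangle+m_\theta(t)$, in both orders.
The values of the two solutions at $(t+s,0)$ have means $m_\theta(t+s)$ and
$m_\theta(t)+m_\theta(s)$. Therefore
\begin{equation}\label{additive}
|m_\theta(t+s)-m_\theta(t)-m_\theta(s)|\le C\sqrt t\,\psi(t)^c .
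\end{equation}
With $s=t=2^k$, this shows that $\Hb(\theta):=-\lim_k2^{-k}m_\theta(2^k)$ exists,
and that $e(t):=m_\theta(t)+t\Hb(\theta)$ satisfies
$|e(2^k)|\le C2^{k/2}\psi(2^k)^c$. The case $k=0$ and \eqref{short} give
$|\Hb-H|\le C$ and $\sup_{[0,1]}|e|\le C$. Using \eqref{additive} again with
$t=2^k$, we get
\[
\sup_{[0,2^{k+1}]}|e|\le\sup_{[0,2^k]}|e|+C2^{k/2}\psi(2^k)^c .
\]
By \eqref{psi}, $|e(t)|\le C\sqrt t\,\psi(t)^c$ for all $t\ge1$, which proves the
estimate. The Lipschitz bound on $\Hb$ comes from \eqref{lip theta}.
\end{proof}

\subsection{Translations of the noise}
Fix $\theta$. Let $X$ and $X'$ be characteristics started at $(t,x)$ and $(t,x')$,
independent for given $W$, and write $\bP,\bE$ for their joint law and
expectation. We define
\[
K_t(x,x'):=\bE\int_0^tDR(X_s-X'_s)\,ds .
\]
By Lemma \ref{malliavin} and the definition of $R$,
\begin{equation}\label{bracket}
K_t(x,x')=-\int_0^t\!\int D_y\cD_{s,y}u_\theta(t,x)\;\cD_{s,y}u_\theta(t,x')\,dy\,ds .
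\end{equation}
Since $DR$ is odd, $K_t(x,x')=-K_t(x',x)$. For a stopping time $\sigma$ with values
in $[0,t]$, the strong Markov property gives
\begin{equation}\label{markov}
K_t(x,x')=\bE\Big[\int_\sigma^tDR(X_s-X'_s)\,ds+K_\sigma(X_\sigma,X'_\sigma)\Big].
\end{equation}

\begin{lemma}\label{Kbound}
Almost surely, $|K_t(x,x')|\le C$ for all $t\ge0$ and $x,x'\in\R^d$.
\end{lemma}

\begin{proof}
Fix $t_0$ and let $M\le t_0\|DR\|_\infty$ be the supremum of $|K_t(x,x')|$ over
$t\le t_0$ and $x,x'\in\R^d$. We claim that
\begin{equation}\label{contract}
|K_t(x,x')|\le\|DR\|_\infty+(1-c)M\quad\text{for }t\le t_0 .
\end{equation}
This is clear if $t\le1$. Let $t>1$ and $|x-x'|\le r_0$. By the Gaussian lower
bound for diffusions with bounded drift \cite{Aro}, the laws of $X_{t-1}$ and
$X'_{t-1}$ both dominate a measure $\nu$ of mass at least $c$. By antisymmetry,
the integral of $K_{t-1}$ against $\nu\otimes\nu$ vanishes. So \eqref{contract}
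follows from \eqref{markov} with $\sigma=t-1$.

If $|x-x'|>r_0$, we use \eqref{markov} with $\sigma$ the first time at which
$|X-X'|=r_0$, and $\sigma=0$ if there is no such time. The integral term is zero,
and we are back in the previous cases. Taking the supremum in \eqref{contract} we
obtain $M\le\|DR\|_\infty/c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{diffusive}]
(i) Let $A:=h_\theta(t,a)-h_\theta(t,0)$ and $k\in\N$. Lemma \ref{ibp} with
$I=\R$, $F=h_\theta(t,0)$ and $G=A^{2k-1}$, combined with \eqref{bracket}, gives
\begin{equation}\label{stein}
\EE A^{2k}=(2k-1)\int_0^1\EE\Big[A^{2k-2}\,
\big\langle a,K_t(\lambda a,a)-K_t(\lambda a,0)\big\rangle\Big]d\lambda .
\end{equation}
By Lemma \ref{Kbound}, $\EE A^{2k}\le C(2k-1)|a|\,\EE A^{2k-2}$, and (i) follows by
induction.

(ii) We may assume $0<s\le t$. Put $F_a:=u_\theta(t,0)\circ T_a^{(-\infty,s)}$. Let
$\nu_a$ be the law, for given $W$, of $X_s+a$, where $X$ is the characteristic from
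$(t,0)$ for the translated noise. Before time $s$, the drift of this
characteristic is the original one translated by $a$. Hence \eqref{shiftD}, Lemma
\ref{malliavin} and the Markov property at time $s$ give
\[
\cD_{r,y}F_a=\int\cD_{r,y}u_\theta(s,x)\,\nu_a(dx)\quad\text{for }r<s .
\]
Since $\EE F_a^2=\EE F_0^2$, we deduce from Lemma \ref{ibp} and \eqref{bracket} that
\begin{align*}
\EE(F_a-F_0)^2&=-2\,\EE\big[(F_a-F_0)F_0\big]\\
&=-2\int_0^1\EE\iint\langle a,K_s(x,x')\rangle\,\nu_{\lambda a}(dx)\,\nu_0(dx')\,d\lambda .
\end{align*}
We conclude by Lemma \ref{Kbound}.
\end{proof}

\subsection{The variance}
Fix $\theta$ and $t\ge1$, and let $\cQ$ be the spectral measure of
$F:=u_\theta(t,0)$. Then $\Sigma\subset(0,t)$ almost everywhere. By \eqref{count}
and Lemma \ref{malliavin},
\begin{equation}\label{points}
\int\#\Sigma\,d\cQ\le R(0)\,t .
\end{equation}
To bound the total mass of $\cQ$, we shall show that $\Sigma$ has many points.
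Proposition \ref{diffusive}(ii) reads
$\int(1-\cos\langle a,P_{(-\infty,s)}\rangle)\,d\cQ\le C|a|$. We average this over a
centered Gaussian vector $a$ with covariance $\ell^2\,\mathrm{Id}$ and obtain
\begin{equation}\label{momentum}
\cQ\big(|P_{(-\infty,s)}|>1/\ell\big)\le C\ell\quad\text{for all $s\in\R$ and $\ell>0$.}
\end{equation}

A \emph{grid} of mesh $\tau$ is a partition of $\R$ into the intervals
$[s_0+j\tau,s_0+(j+1)\tau)$, $j\in\Z$. An interval is \emph{occupied} if it meets
$\Sigma$. Given an integer $m\ge2$, an occupied interval is \emph{isolated} if the
$m^6$ intervals on its left and the $m^6$ intervals on its right are all
unoccupied. The key step is that isolated intervals are rare at every scale.

\begin{lemma}\label{isolated}
Let $\tau\ge1$ and $4m^6\tau\le t$. For every grid of mesh $\tau$,
\[
\int\#\{\text{isolated intervals}\}\,d\cQ\le\frac{Ct}m .
\]
\end{lemma}

\begin{proof}
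Set $r:=(\Lambda+2d+r_0)\,m\tau$ and $\ell:=m^4r$. We count separately the isolated
intervals $I$ with $|P_I|>2/\ell$ and those with $|P_I|\le2/\ell$.\smallskip

\emph{Step 1: large momentum.} Let $I$ be isolated. The function
$s\mapsto P_{(-\infty,s)}$ is constant on each of the two empty stretches of length
$m^6\tau$ adjacent to $I$, and its two values differ by $P_I$. If $|P_I|>2/\ell$,
its modulus exceeds $1/\ell$ on one of the stretches, which then lies in $[0,2t]$.
A given time belongs to at most two such stretches. By \eqref{momentum}, these
intervals contribute at most
\[
\frac2{m^6\tau}\int_0^{2t}\cQ\big(|P_{(-\infty,s)}|>1/\ell\big)\,ds
\le\frac{Ct\ell}{m^6\tau}\le\frac{Ct}m .
\]

\emph{Step 2: small momentum.} Split the grid into blocks of $m$ consecutive
intervals. At most $3t/(m\tau)$ blocks meet $(0,t)$, and an isolated interval is
the only occupied one in its block. Let $\Gamma=I_1\cup\dots\cup I_m$ be a block
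meeting $(0,t)$, and put
\[
E_j:=\big\{\emptyset\ne\Sigma\cap\Gamma\subset I_j,\ |P_{I_j}|\le2/\ell\big\}.
\]
It is enough to prove that
\begin{equation}\label{block}
\sum_{j=1}^m\cQ(E_j)\le C\tau .
\end{equation}

On an enlarged probability space, let $a_1,\dots,a_m$ be independent centered
Gaussian vectors with covariance $\ell^2\,\mathrm{Id}$, independent of $W$. Let
$T:=T^{I_1}_{a_1}\circ\dots\circ T^{I_m}_{a_m}$. Denote by $\cG_j$ the
$\sigma$-algebra generated by $W$ at times in $I_j\cup(\R\setminus\Gamma)$, and set
$F_j:=\EE[F\circ T\mid\cG_j]$. The spectral measure of $F_j$ is
\[
\mathbf 1_{\{\Sigma\cap\Gamma\subset I_j\}}\exp\big(-\ell^2|P_{I_j}|^2\big)\,\cQ .
\]
Applying \eqref{count} to $F_j$, we get
\begin{equation}\label{poincare}
\cQ(E_j)\le e^4\,\EE\int_{I_j}\int|\cD_{s,y}F_j|^2\,dy\,ds .
\end{equation}

Given $W$ and $a_1,\dots,a_m$, let $X$ be the characteristic from $(t,0)$ for the
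noise translated by $T$. From now on $\PP$ and $\EE$ also include the randomness of
$X$. By \eqref{shiftD} and Lemma \ref{malliavin},
\[
\cD_{s,y}F_j=\EE\big[\rho(X_s+a_j-y)\mid\cG_j\big]\quad\text{for }s\in I_j\cap(0,t),
\]
and the derivative vanishes for $s\notin(0,t)$. If $\pi_{j,s}$ is the conditional
law of $X_s+a_j$ given $\cG_j$, it follows that
\begin{equation}\label{overlap}
\int|\cD_{s,y}F_j|^2dy=\iint R(x-x')\,\pi_{j,s}(dx)\,\pi_{j,s}(dx')
\le C\,\pi_{j,s}^{\otimes2}\big(|x-x'|\le r_0\big).
\end{equation}

Let $U$ be the position of $X$ at time $\min\{t,\sup\Gamma\}$. Since the drift is
bounded by $\Lambda$, Chebyshev's inequality gives $\PP(|X_s-U|>r)\le1/m$ for
$s\in\Gamma\cap(0,t)$. Let $\nu_j$ be the conditional law of $U+a_j$ given $\cG_j$,
and define
\[
\mathcal A_j:=\big\{x\in\R^d:\ \nu_j(\{x':|x'-x|\le3r\})\ge1/m\big\}.
\]
Considering two conditionally independent copies of $(X_s+a_j,U+a_j)$, we find
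\begin{align*}
\EE\,\pi_{j,s}^{\otimes2}\big(|x-x'|\le r_0\big)
&\le\frac2m+\EE\,\nu_j^{\otimes2}\big(|x-x'|\le3r\big)\\
&\le\frac3m+\EE\,\nu_j(\mathcal A_j)=\frac3m+\PP(U+a_j\in\mathcal A_j).
\end{align*}
Together with \eqref{poincare} and \eqref{overlap}, this yields
\begin{equation}\label{follow}
\sum_{j=1}^m\cQ(E_j)\le C\tau\Big(1+\sum_{j=1}^m\PP(U+a_j\in\mathcal A_j)\Big).
\end{equation}

\emph{Step 3: the events in \eqref{follow} are almost disjoint.} The set
$\mathcal A_j$ contains at most $m$ points at mutual distance larger than $6r$, so
it is covered by $m$ closed balls of radius $6r$. If $U+a_j\in\mathcal A_j$ and
$U+a_k\in\mathcal A_k$ with $j\ne k$, then $a_j-a_k$ lies in the difference set
$\mathcal A_j-\mathcal A_k$, which is covered by $m^2$ balls of radius $12r$. This
set depends only on $W$, whereas $a_j-a_k$ is independent of $W$ and has a density
bounded by $C\ell^{-d}$. The probability that both events occur is therefore at
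most $Cm^2(r/\ell)^d\le Cm^{-2}$. By Bonferroni's inequality,
\[
\sum_{j=1}^m\PP(U+a_j\in\mathcal A_j)\le1+\binom m2Cm^{-2}\le C .
\]
This proves \eqref{block}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{variance}]
Let $n(\tau)$ be the integral with respect to $\cQ$ of the number of occupied
intervals in a grid of mesh $\tau$, averaged over the offset $s_0\in[0,\tau)$. Since
$\Sigma\neq\emptyset$, and by \eqref{points},
\[
\Var F\le n(\tau)\le Ct\quad\text{for every }\tau>0 .
\]
Set $M:=4m^6$. We claim that
\begin{equation}\label{recursion}
n(M\tau)\le\tfrac34\,n(\tau)+Ct/m\quad\text{if $\tau\ge1$ and $M\tau\le t$.}
\end{equation}
Take a grid of mesh $\tau$ with uniform offset, and choose uniformly one of the $M$
ways of grouping its intervals into a grid of mesh $M\tau$. The offset of the coarse
grid is again uniform. Give each occupied fine interval the weight $1/k$, where $k$
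is the number of occupied fine intervals in the same coarse interval. The weights
add up to the number of occupied coarse intervals. An occupied fine interval which
is not isolated has an occupied companion at most $m^6$ steps away, and the coarse
grid separates the two with probability at most $1/4$. Its mean weight is thus at
most $3/4$. Now \eqref{recursion} follows from Lemma \ref{isolated}.

We iterate \eqref{recursion} $k:=\lfloor\log t/\log M\rfloor$ times, starting from
$\tau=1$, and get
\[
\Var F\le Ct\,\big((3/4)^k+1/m\big).
\]
For $m:=1+\lceil1/\psi(t)\rceil$ we have $k\ge c\sqrt{\log t}-C$, and the proof is
complete.
\end{proof}

\section{The effective Hamiltonian in one space dimension}\label{sec diff}

\subsection{Differentiability and its consequences}
From now on $d=1$. The following is the main result of the paper.

\begin{theorem}\label{main}
Assume (H1), (F1) and (F2), and let $\Hb$ be given by Theorem \ref{rate}. Then
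$\Hb\in C^1(\R)$. Moreover, there are constants $C,c>0$, depending only on
$\Lambda$ and $\rho$, such that
\[
|\Hb'(\theta+r)-\Hb'(\theta)|\le C\exp\big(-c\sqrt{\log(1/r)}\big)
\quad\text{for all $\theta\in\R$ and $r\in(0,1]$.}
\]
\end{theorem}

\begin{remark}
The forcing smooths the Hamiltonian but does not make it convex. For instance, let
$H(p)$ be the distance from $p$ to $N\Z$. Then $\Lambda=1$, so $|\Hb-H|\le C$ with
$C$ independent of $N$. For large $N$, neither $\Hb$ nor $-\Hb$ is level-set
convex.
\end{remark}

Before the proof we give an application. It uses the following extension of
Theorem \ref{rate} to slightly curved data, which is also needed for Theorem
\ref{main}.

\begin{lemma}\label{step}
Let $s\ge0$ and $\tau\ge1$, and let $\phi\in C^2(\R)$ be deterministic with
$|\phi''|\le\kappa$. There is a random function $\Xi\ge0$ such that
\[
\big|S_{s,s+\tau}\phi-\phi+\tau\Hb(\phi')\big|\le C\kappa\tau^2+\Xi\ \text{ on }\R,
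\qquad\cN_\tau(\Xi)\le C\sqrt\tau\,\psi(\tau)^{c_1},
\]
where $c_1>0$ is the exponent in Theorem \ref{rate}.
\end{lemma}

\begin{proof}
For $p\in\R$ let $l_p(x):=px$ and
$\mathcal E_p:=S_{s,s+\tau}l_p-l_p+\tau\Hb(p)$. Theorem \ref{rate} bounds
$\cN_\tau(\mathcal E_p)$, and \eqref{lip theta} gives
$|\mathcal E_p-\mathcal E_{p'}|\le2\Lambda\tau|p-p'|$. Fix $x$ and apply
\eqref{repr} to $\phi$ and to its tangent line at $x$. We obtain
\[
\big|S_{s,s+\tau}\phi(x)-\phi(x)+\tau\Hb(\phi'(x))-\mathcal E_{\phi'(x)}(x)\big|
\le\frac\kappa2\,\bE^{s+\tau,x}|X_s-x|^2\le C\kappa\tau^2 .
\]
For $x\in[j\tau,(j+1)\tau)$ we have $|\phi'(x)-\phi'(j\tau)|\le\kappa\tau$. It is
therefore enough to set $\Xi:=|\mathcal E_{\phi'(j\tau)}|$ on this interval.
\end{proof}

\begin{cor}\label{transport}
Assume (H1), (F1) and (F2). Let $\theta\in\R$, let $g$ be uniformly continuous on
$\R$, and let $\delta_\eps\to0$ with $\delta_\eps\ge\sqrt\eps$. If $u^\eps$ solves
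\eqref{HJe} with datum $\theta x+\delta_\eps g(x)$, then for every $t>0$
\[
\frac{u^\eps(t,x)-\theta x+t\Hb(\theta)}{\delta_\eps}-g\big(x-t\Hb'(\theta)\big)\to0
\quad\text{as }\eps\to0^+,
\]
in probability, locally uniformly in $x$.
\end{cor}

\begin{proof}
By uniform approximation and \eqref{repr}, we may assume that $g$ has bounded first
and second derivatives. In this proof $C$ may depend on $g$. Fix $N\in\N$, write
$\delta=\delta_\eps$ and $\tau:=t/(\eps N)$, and put
\[
\phi_k(x):=\theta x-k\tau\Hb(\theta)
+\frac\delta\eps\,g\big(\eps(x-k\tau\Hb'(\theta))\big),\qquad0\le k\le N .
\]
Then $|\phi_k''|\le C\delta\eps$. Since $\Hb$ is differentiable at $\theta$,
\[
|\phi_{k+1}-\phi_k+\tau\Hb(\phi_k')|\le C\delta\eps\tau^2+o(\delta\tau)
\quad\text{uniformly on }\R .
\]
By Lemma \ref{step}, $|S_{k\tau,(k+1)\tau}\phi_k-\phi_{k+1}|\le\alpha+\Xi_k$, where
$\alpha=C\delta\eps\tau^2+o(\delta\tau)$ is a constant and
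$\cN_\tau(\Xi_k)=o(\eps^{-1/2})$. Let
$e_k:=(|S_{0,k\tau}\phi_0-\phi_k|-k\alpha)_+$. Comparing $S_{0,k\tau}\phi_0$ with
$\phi_k\pm k\alpha$ by means of \eqref{local}, we get
\[
\cN_\tau(e_{k+1})\le C\,\cN_\tau(e_k)+\cN_\tau(\Xi_k).
\]
As $e_0=0$, it follows that $\cN_\tau(e_N)=o(\eps^{-1/2})=o(\delta/\eps)$. The
expression in the statement is bounded in absolute value by
$(\eps/\delta)(N\alpha+e_N(x/\eps))$, and $\eps N\alpha/\delta\le Ct^2/N+o(1)$. We
let $\eps\to0^+$ and then $N\to\infty$.
\end{proof}

\subsection{Roughness and mean value inequalities}
We turn to the proof of Theorem \ref{main}. The first step is to show that
Proposition \ref{diffusive}(i) is sharp at large times. This is the only place
where the monotonicity of $R$ is used.

\begin{prop}\label{rough}
For every $\theta\in\R$ and $L\ge2r_0$,
\[
\liminf_{t\to\infty}\|h_\theta(t,L)-h_\theta(t,0)\|_2\ge c\sqrt L .
\]
\end{prop}

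\begin{proof}
By \eqref{stein} with $k=1$, antisymmetry and stationarity,
\begin{equation}\label{sumrule}
\|h_\theta(t,L)-h_\theta(t,0)\|_2^2=2\int_0^L\EE K_t(0,x)\,dx .
\end{equation}
Fix $x>0$ and let $X,X'$ be conditionally independent characteristics from $(t,0)$
and $(t,x)$. Let $\sigma$ be the first time at which they meet, with $\sigma=0$ if
they do not. Since $K_\sigma(y,y)=0$ and $K_0=0$, \eqref{markov} gives
\[
K_t(0,x)=\bE\int_\sigma^tR'(X_s-X'_s)\,ds .
\]
Here $X_s<X'_s$, so the integrand is nonnegative by (F2).

Since $R(-r_0)=0<R(0)$, there is $r_1\in(0,r_0)$ such that $R'\ge c$ on a
neighborhood of $-r_1$ contained in $(-r_0,0)$. Suppose that $x\ge r_0$. On the event
$\{\sigma\ge1\}$, the process $X-X'$ reaches $-r_1$ at a time in $[1,t]$, before the
paths meet. Its drift is bounded by $2\Lambda$. After its first visit to $-r_1$, it
therefore stays in that neighborhood for a time $c$ with probability at least $c$.
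Hence
\begin{equation}\label{Klower}
K_t(0,x)\ge c\,\bP(\sigma\ge1)\quad\text{for }x\ge r_0 .
\end{equation}

It remains to show that the paths do meet. For an integer $n<t$, let $\Gamma_n$ be
equal to $X'_{t-n}-X_{t-n}$ if $\sigma<t-n$, and to $0$ otherwise. After $\sigma$
the two paths have the same conditional law. Moreover, the drift is stationary in
space. Consequently
\[
\EE\,\bE\,\Gamma_n=\EE\,\bE\big[X'_{t-n}-X_{t-n}\big]=x .
\]
Let $q_n:=\EE\,\bP(\Gamma_n>0)$, which is nonincreasing in $n$, and let $\eta>0$. If
$q_n\ge\eta$, Markov's inequality gives
$\EE\,\bP(0<\Gamma_n\le2x/\eta)\ge\eta/2$. Two paths at distance at most $2x/\eta$
meet within one unit of time with a probability which is bounded below uniformly in
the drift. Thus $q_{n+1}\le q_n-c_{x,\eta}$, provided $n+1<t$. It follows that
$q_n<\eta$ as soon as $1/c_{x,\eta}<n<t$. So $\EE\,\bP(\sigma\ge1)\to1$ as
$t\to\infty$, and we conclude by \eqref{sumrule}, \eqref{Klower} and Fatou's lemma.
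\end{proof}

We now combine this lower bound with the rate of homogenization.

\begin{prop}\label{meanvalue}
There is $\delta_0>0$, depending only on $\Lambda$ and $\rho$, with the following
property. For all $\theta\in\R$ and $\delta\in(0,\delta_0]$ there are real random
variables $Z^+$ and $Z^-$ such that
\begin{equation}\label{moments}
\EE Z^\pm=0,\qquad\EE(Z^\pm)^2\ge c\,\delta^2,\qquad\EE|Z^\pm|^3\le C\delta^3,
\end{equation}
and
\[
\pm\big(\EE\,\Hb(\theta+Z^\pm)-\Hb(\theta)\big)\le C\,\delta\,\psi(1/\delta)^c .
\]
\end{prop}

\begin{proof}
If $u$ solves \eqref{HJ1}, then $-u$ solves the equation with Hamiltonian
$-H(-\,\cdot)$ and forcing $-\xi$, whose effective Hamiltonian is $-\Hb(-\,\cdot)$.
So it suffices to construct $Z^+$. Write $h=h_\theta$ and set
\[
L:=\delta^{-2},\qquad\mu:=\delta^{-3},\qquad
V(t,x):=\max_{y\in\R}\Big\{h(t,x+y)-\frac{y^2}{2\mu}\Big\}.
\]
Let $Y(t,x)$ be the largest maximizer. The triple $(h,V,Y)$ is stationary in $x$. We
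shall take $Z^+=Y(t,0)/\mu$ at a suitable time.\smallskip

\emph{Step 1: upper bounds.} Let $O(r):=\max_{|y|\le r}|h(t,y)-h(t,0)|$. By
\eqref{holder}, $\|O(r)\|_q\le C_q\sqrt r$. At $x=0$, a point with $r<|y|\le2r$ can
do as well as $y=0$ only if $O(2r)\ge r^2/(2\mu)$. This event has probability at
most $C_q(L/r)^{3q/2}$. Summing over $r=2^kL$, we see that the maximum is attained
and that
\begin{equation}\label{Ybound}
\|Y(t,0)\|_q\le C_q\,L\quad\text{for every }q<\infty .
\end{equation}
Since $0\le V(t,0)-h(t,0)\le O(|Y(t,0)|)$, we also get
\begin{equation}\label{Vbound}
\begin{split}
\|V(t,0)-h(t,0)\|_4&\le\|O(L)\|_4
+\sum_{k\ge0}\|O(2^{k+1}L)\|_8\,\PP\big(|Y(t,0)|>2^kL\big)^{1/8}\\
&\le C\sqrt L .
\end{split}
\end{equation}
The function $V(t,\cdot)$ is semiconvex, and its derivative is $Y(t,\cdot)/\mu$ almost
everywhere. Thus
\begin{equation}\label{Vincrement}
V(t,L)-V(t,0)=\frac1\mu\int_0^LY(t,x)\,dx .
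\end{equation}
Taking expectations, we find that $\EE Y(t,0)=0$.\smallskip

\emph{Step 2: a lower bound.} Let $\beta:=\|Y(t,0)\|_2/L$. The event
$\{|Y(t,0)|>\sqrt\beta L\}$ has probability at most $\beta$. By \eqref{Vbound},
\[
\|V(t,0)-h(t,0)\|_2\le\|O(\sqrt\beta L)\|_2+C\beta^{1/4}\sqrt L
\le C\beta^{1/4}\sqrt L .
\]
By \eqref{Vincrement}, $\|V(t,L)-V(t,0)\|_2\le\beta L^2/\mu=\beta\sqrt L$. Therefore
\[
\|h(t,L)-h(t,0)\|_2\le(\beta+C\beta^{1/4})\sqrt L ,
\]
and Proposition \ref{rough} shows that $\beta\ge c$ for all large $t$. Since
$L/\mu=\delta$, the variable $Y(t,0)/\mu$ satisfies \eqref{moments} for all large
$t$.\smallskip

\emph{Step 3: one time step.} Put $\eta:=\psi(1/\delta)^{c_1/3}$ and $\tau:=\eta L$.
If $\delta_0$ is small, then $1/\delta\le\tau\le L$, so that
$\psi(\tau)^{c_1}\le\eta^3$. By Theorem \ref{rate} and \eqref{Vbound},
$\EE V(t,0)/t\to-\Hb(\theta)$ as $t\to\infty$. Hence there are arbitrarily large $t$
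for which
\begin{equation}\label{goodtime}
\EE V(t+\tau,0)-\EE V(t,0)\ge-\tau\Hb(\theta)-\tau^2/\mu .
\end{equation}
We fix such a $t$, so large that $Z^+:=Y/\mu$, with $Y:=Y(t+\tau,0)$, satisfies
\eqref{moments}.

Let $\phi(x):=\theta x+x^2/(2\mu)$. By the definition of $V$, we have
$u_\theta(t,\cdot)\le V(t,0)+\phi$. Comparison and Lemma \ref{step} give, for every
$y\in\R$,
\[
u_\theta(t+\tau,y)-\phi(y)\le V(t,0)-\tau\Hb(\theta+y/\mu)+C\tau^2/\mu+\Xi(y).
\]
For $y=Y$ the left-hand side equals $V(t+\tau,0)$. Taking expectations and using
\eqref{goodtime}, we arrive at
\begin{equation}\label{jensen}
\EE\,\Hb(\theta+Z^+)-\Hb(\theta)\le C\,\frac\tau\mu+\frac{\EE\,\Xi(Y)}\tau .
\end{equation}
Let $J:=\lfloor Y/\tau\rfloor$. Two applications of the Cauchy-Schwarz inequality,
followed by \eqref{Ybound}, give
\[
\EE\,\Xi(Y)\le\cN_\tau(\Xi)\sum_{j\in\Z}\PP(J=j)^{1/2}
\le C\,\cN_\tau(\Xi)\,(1+\EE J^2)^{1/2}\le C\,\frac L\tau\,\sqrt\tau\,\eta^3 .
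\]
Since $\tau/\mu=\eta\delta$ and $L\tau^{-3/2}=\eta^{-3/2}\delta$, the right-hand side
of \eqref{jensen} is at most $C\eta\delta$.
\end{proof}

The remaining step is deterministic. It says that a function which almost satisfies
both mean value inequalities is almost affine.

\begin{lemma}\label{flat}
Let $f:\R\to\R$ be $\Lambda$-Lipschitz, $\delta>0$ and $\eta\in(0,1]$. Suppose that
for every $\theta$ there are $Z^\pm$ satisfying \eqref{moments} and
$\pm(\EE f(\theta+Z^\pm)-f(\theta))\le\delta\eta$. Set $r:=\delta\eta^{-3/4}$. Then,
on every interval of length $2r$, the function $f$ differs from its chord by at most
$Cr\eta^{1/4}$.
\end{lemma}

\begin{proof}
We may take the interval to be $[-r,r]$. Let $g$ be the difference between $f$ and the
affine function which agrees with it at $\pm r$. Then $g$ is $2\Lambda$-Lipschitz on
$\R$. By symmetry it suffices to bound $g$ from below. With $c$ as in
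\eqref{moments}, set $\kappa:=2\eta/(c\delta)$ and
$\varphi(\theta):=g(\theta)-\kappa\theta^2$. Note that $\kappa r\le C\eta^{1/4}$. Let
$\theta_*$ minimize $\varphi$ on $[-r,r]$, let $\varrho:=r-|\theta_*|$, and let $Z$ be
the variable $Z^+$ associated with $\theta_*$. By assumption,
\[
\EE\,\varphi(\theta_*+Z)-\varphi(\theta_*)\le\delta\eta-\kappa\,\EE Z^2\le-\delta\eta .
\]
On the other hand, $\varphi(\theta_*+Z)-\varphi(\theta_*)$ is nonnegative when
$|Z|\le\varrho$, and it is always at least $-C(|Z|+Z^2/r)$. If $\varrho>0$, we
deduce that
\[
\delta\eta\le C\,\EE\big[(|Z|+Z^2/r)\,\mathbf 1_{\{|Z|>\varrho\}}\big]
\le C\delta^3/\varrho^2 .
\]
In all cases, therefore, $\varrho\le C\delta\eta^{-1/2}=Cr\eta^{1/4}$. Since
$g(\pm r)=0$, we get on $[-r,r]$
\[
g\ge\varphi\ge\varphi(\theta_*)\ge-2\Lambda\varrho-\kappa r^2\ge-Cr\eta^{1/4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
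By Proposition \ref{meanvalue}, Lemma \ref{flat} applies to $\Hb$ for every small
$\delta$, with $\eta=C\psi(1/\delta)^c$. The corresponding radius $r\ge\delta$ depends
continuously on $\delta$ and tends to $0$ with it, so it takes all small positive
values. As $\psi(1/\delta)\le\psi(1/r)$, we conclude that, for every small $r$, the
function $\Hb$ is within $Cr\psi(1/r)^c$ of an affine function on each interval of
length $2r$. For the difference quotients
$q_r(\theta):=(\Hb(\theta+r)-\Hb(\theta))/r$ this implies
\begin{equation}\label{quotients}
|q_r(\theta)-q_{r'}(\theta)|+|q_r(\theta)-q_r(\theta+r)|\le C\psi(1/r)^c
\quad\text{for }r/2\le r'\le r .
\end{equation}
Summing over dyadic scales with the help of \eqref{psi}, we obtain
$\sup_\R|q_r-q_{r'}|\le C\psi(1/r)^{c/2}$ for all $r'\in(0,r]$. Hence $q_r$ converges
uniformly, as $r\to0^+$, to a continuous function. Since $\Hb$ is Lipschitz, it is of
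class $C^1$, and $\sup_\R|q_r-\Hb'|\le C\psi(1/r)^{c/2}$. Using \eqref{quotients} once
more,
\[
|\Hb'(\theta+r)-\Hb'(\theta)|\le C\psi(1/r)^{c/2}
\]
for all small $r$. The remaining values of $r\in(0,1]$ are covered by the bound
$|\Hb'|\le\Lambda$.
\end{proof}

\begin{remark}\label{why}
With the variance bound $Ct/\log t$ in place of Proposition \ref{variance}, the same
argument would only show that $\Hb$ is within $Cr|\log r|^{-c}$ of an affine function
at scale $r$, for a small $c$. The function $\theta\sin(\log\log(1/|\theta|))$ has
this property near the origin and is not differentiable there. In the other
direction, a variance bound $Ct^{1-c}$, uniform in $\theta$, would allow one to
replace $\psi(t)$ by $1/t$ in Theorem \ref{rate} and in this section, and would give
$\Hb\in C^{1,\alpha}$ for some $\alpha>0$. We have not been able to prove such a
bound for general $H$.
\end{remark}

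\end{document}
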